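\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,paralist}
\usepackage[text={16.5cm,24.2cm},centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\sL}{\mathsf L}
\newcommand{\sT}{\mathsf T}
\newcommand{\sM}{\mathsf M}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}

\begin{document}

\begin{center}
{\huge Kitaev lattice models as autonomous\\[.4ex] fault-tolerant quantum computers}

\vspace{1.5em}
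Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that the Kitaev model of any finite-dimensional $C^*$-Hopf algebra, and the Levin-Wen model of any unitary fusion category, can be protected against noise by a two-dimensional cellular automaton. The automaton has finitely many states per site. Its rule is the same at all sites, at all times and for all system sizes, and each of its components, classical or quantum, may fail.

Below a constant noise rate, the automaton preserves the protected space on tori of side $L$ for a time exponential in a power of $L$. It also braids and fuses anyons according to a program contained in its initial state, with an error that is exponentially small in a power of their distance. For Fibonacci anyons this gives universal topological quantum computation without an external decoder.

The proof rests on a renormalisation theorem. The histories of the noisy system obey four combinatorial axioms that do not involve the fusion rules, and the coarse-grained histories obey the same axioms with far fewer faults.
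\end{abstract}

\section{Introduction}

{\bf Motivation}\newline
Kitaev introduced his lattice models \cite{Ki} in order to compute with unreliable hardware. Information is stored in a protected space and processed by braiding anyons. The models exist for all finite-dimensional $C^*$-Hopf algebras \cite{BMCA} and, in the form due to Levin and Wen \cite{LW}, for all unitary fusion categories. Their algebraic structure is well understood. In particular, Meusburger \cite{Me} showed that the Kitaev model is a lattice gauge theory for the Drinfeld double and that the operators on its protected space form a quantum moduli algebra.

Topological invariance guards this algebra against errors in a small region. It does not guard it against noise that acts on every site at a constant rate. Such noise creates anyons everywhere, and they have to be removed. This is usually left to an error-free classical computer outside the lattice, which raises three questions.
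\begin{compactenum}
\item Can the protected space be preserved by a mechanism that is itself local, homogeneous and noisy, with a bounded number of states per site?
\item Is this possible for arbitrary non-abelian anyons, whose fusion outcomes are random and are changed by braiding?
\item Can the same mechanism perform the braiding, and hence the computation?
\end{compactenum}

Several parts of this problem have been solved. For the toric code, the threshold theorem of \cite{DKLP} has versions with local but error-free classical processing \cite{Ha,SBL}. Balasubramanian, Davydova and Lake \cite{BDL} gave a local circuit for the toric code in which all components are noisy. Its hierarchical structure is wired in, in space and in time. D\"unnweber, Styliaris and Trivedi \cite{DST} constructed a homogeneous noisy automaton in two dimensions that computes with concatenated codes, and proposed the toric code as a further problem. See also \cite{PHP} on fault tolerance with little external control.

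For non-abelian anyons, Wootton and Hutter \cite{WH} proved a threshold for perfect measurements. Dauphinais and Poulin \cite{DP} allowed measurement errors for non-cyclic anyons, a class that excludes the Fibonacci anyon. Thresholds under circuit noise were obtained recently by Lyons and Brown \cite{LB} and by Ren, Davydova, Balasubramanian and Bauer \cite{RDBB}. To our knowledge, no earlier result protects non-abelian anyons with a homogeneous controller that is itself noisy.

{\bf Main results}\newline
We answer all three questions affirmatively. Each site of the model is given a classical register with finitely many states. In one step a site may pass its anyon to a neighbour, measures whether it holds an anyon, and updates its register from those of its neighbours. The following summarises Theorem \ref{th:main} and Corollaries \ref{cor:memory} and \ref{cor:read}.

\begin{theorem*}
For every Kitaev model of a finite-dimensional $C^*$-Hopf algebra and every Levin-Wen model of a unitary fusion category, there are such an automaton and constants $Q,\beta,p_0>0$ with the following properties. Let $n\geq1$, let the side $L$ of the torus be a multiple of $4Q^{n+1}$, and let local stochastic noise of rate at most $p_0$ act on all operations for $t$ steps. Then, for suitable initial registers and up to an error probability $tL^\beta\exp(-2^n)$:
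\begin{compactenum}
\item Every initial state in the protected space is restored exactly once the noise stops.
\item Anyons at distances of order $Q^n$ are braided and fused according to a program stored in the registers. All topological observables, including the fusion outcomes, have their ideal distribution.
\end{compactenum}
\end{theorem*}

For $L=4Q^{n+1}$ the lifetime is at least $\exp(cL^\alpha)$ with $c>0$ and $\alpha=\log2/\log Q$. Time is discrete and synchronous, and the initial state is assumed to be given. Our constants are very large.

{\bf Detailed description of results}\newline
The proof has three layers.

$\bullet$ {\bf Anyon lattices:} We use three properties of the models. An anyon can be moved to a neighbouring site, no local operator creates a single anyon, and an operator that preserves the vacuum around a rectangle can be pushed into it. For Kitaev models they follow from the Haar integrals and the triangle operators (Proposition \ref{prop:kitaev}).

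$\bullet$ {\bf Renormalisation:} The anyons and faults of a history form a subset of space-time, its {\em web}. Isolated parts of a web can be erased, and afterwards no box is entered or left by exactly one anyon. This property replaces the charge bookkeeping that is available for abelian anyons. The central result, Theorem \ref{th:renorm}, states that it is inherited by the coarse-grained history, together with the rule of the automaton. A comparison with the time reverse of the ideal process then recovers the quantum state.

$\bullet$ {\bf Sparsity:} The faults of the coarse-grained history are not locally stochastic. We cover them by random families of cubes, a description that is stable under coarse-graining, and show that its parameter is squared at each level (Proposition \ref{prop:sparse}).

The classical architecture, a self-simulating automaton whose coordinates are maintained by Toom's rule \cite{To}, is due to G\'acs \cite{G1} and was brought to quantum memories in \cite{DST}. Collecting excitations on a coarser lattice follows \cite{Ha,BDL}, and testing neutrality by fusion follows \cite{WH,DP,LB}. Lemma \ref{lem:tree} adapts the explanation trees of \cite{BS,G2}.

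{\bf Structure of the article:} Section \ref{sec:back} introduces anyon lattices, automata and noise. Section \ref{sec:models} treats Kitaev and Levin-Wen models, and Section \ref{sec:aut} constructs the automaton. Section \ref{sec:webs} reduces quantum histories to combinatorial data, which are renormalised in Section \ref{sec:renorm}. Section \ref{sec:sparse} contains the probability estimates and Section \ref{sec:main} the main theorem.

\section{Background}\label{sec:back}

\subsection{Notations and conventions}

Sites are elements of $\ZZ_L^2$, and $e_1,e_2$ are the unit vectors. The neighbours of $x$ are $x\pm e_1$ and $x\pm e_2$. Distances in space and in space-time refer to the maximum norm, and $A^{+j}$ is the set of points at distance at most $j$ from $A$. A rectangle is {\bf small} if its sides have at most $L/2$ sites. Each site carries a copy of a finite-dimensional Hilbert space. Given commuting projectors $G_x$, we write $G[A]=\prod_{x\in A}G_x$.

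\subsection{Anyon lattices}

\begin{definition}\label{def:lattice}
An {\bf anyon lattice} of range $r\geq1$ is a translation invariant family of commuting orthogonal projectors $G_x$, supported in $x^{+r}$, with the following properties for all large $L$. In {\rm(K2)} and {\rm(K3)}, $O$ is any operator supported in a rectangle $R$ for which $R^{+r}$ is small.
\begin{compactenum}[\rm(K1)]
\item For neighbours $x,x'$ there are operators $K_j$ supported in $x^{+r}$ with
$$\textstyle\sum_jK_j^*K_j=1-G_x,\qquad G_xK_j=K_j,\qquad G_zK_jG_z=K_jG_z\quad(z\neq x,x').$$
\item For $x\in R$ one has $G[R^{+r}\setminus\{x\}]\,O\,G[R^{+r}]\in\mathbb C\,G[R^{+r}]$.
\item For a non-empty rectangle $R_0\subset R$ and $G=G[R^{+r}\setminus R_0]$, there is an operator $O_0$ supported in $R_0^{+r}$ with $GOG=O_0G$.
\end{compactenum}
\end{definition}

A site is {\bf empty} if $G_x=1$ and {\bf occupied} if $G_x=0$. The channel $M_{x,x'}$ with Kraus operators $G_x$ and $K_j$ is the {\bf move} from $x$ to $x'$. We fix one move for each direction, independently of $L$, and use its translates.

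For a set $Z$ of sites, let $\Pi_Z=G[\ZZ_L^2\setminus Z]$ and denote its image by $\HH(Z)$. The algebra $\MM(Z)$ of {\bf topological observables} is the commutant in $\End(\HH(Z))$ of the operators $\Pi_ZE\Pi_Z$ with $E$ supported in $Z^{+r}$. Thus $\HH(\emptyset)$ is the protected space and $\MM(\emptyset)$ its full operator algebra. If the points of $Z$ are far apart, then (K2) and its adjoint show that $G_z\in\MM(Z)$ for $z\in Z$.

\begin{definition}\label{def:program}
A {\bf braiding program} on $\ZZ_\Lambda^2$ is a sequence of sets $Z_0,\ldots,Z_g=Z$, each consisting of points at mutual distance at least $20$. In the $i$th {\bf stage}, $Z_i$ is obtained by moving one point of $Z_{i-1}$ along a horizontal or vertical segment of length at most $\Lambda/4$. The other points have distance at least $20$ from the segment, except that one of them may be its end point. In that case the two points are {\bf fused}.
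\end{definition}

If $L=Q^n\Lambda$ with $Q$ odd, we identify the points of $\ZZ_\Lambda^2$ with the centres of squares of side $Q^n$ that tile $\ZZ_L^2$. The {\bf ideal process} $\Phi_{\rm id}$ of the program is the composite of the moves $M_{x,x'}$ along the rescaled segments. By (K1) it maps states on $\HH(Z_0)$ to states on $\HH(Z)$.

\subsection{Automata and noise}

\begin{definition}\label{def:aut}
An {\bf automaton} for an anyon lattice consists of a finite set $\Sigma$, a {\bf request} $d:\Sigma\to\{0,\pm e_1,\pm e_2\}$ and a {\bf rule} $f:\Sigma^5\times\{0,1\}\to\Sigma$. Each site has a register with content $s_t(x)\in\Sigma$. With $d_t(x)=d(s_{t-1}(x))$, step $t$ consists of three layers:
\begin{compactenum}
\item If $d_t(x)\neq0$ and $d_t$ vanishes on the rest of $x^{+5r}$, apply the move from $x$ to $x+d_t(x)$.
\item Measure all $G_x$. Set $y_t(x)=1$ if $x$ is occupied and $y_t(x)=0$ otherwise.
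\item Update the registers by
\begin{equation}\label{eq:rule}
s_t(x)=f\big(s_{t-1}(x),s_{t-1}(x\pm e_1),s_{t-1}(x\pm e_2),y_t(x)\big).
\end{equation}
\end{compactenum}
\end{definition}

A step is a channel that commutes with all translations. With a buffer at each site, it is a circuit of bounded depth in which the gates belonging to a site $x$ act within $x^{+5r}$.

{\bf Noise of rate $p$} is a random set of {\bf faults} $(x,t)$ such that any $j$ given points are all faults with probability at most $p^j$. At a fault, the gates of $x$ in step $t$ are replaced by arbitrary channels on the sites and registers in $x^{+5r}$. These channels may depend on the whole set of faults and may share an environment.

\section{Kitaev models and Levin-Wen models}\label{sec:models}

For a site $x$, denote by $f(x)$ the face of the square lattice with lower left corner $x$. To verify (K1) we use the following observation. Suppose that finitely many operators $K=G_xK$ have no common kernel and commute with certain projectors $G_z$. After multiplication on the right by $(\sum K^*K)^{-1/2}(1-G_x)$ they still commute with these projectors and satisfy the first two identities in (K1).

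\subsection{Kitaev models}

Let $H$ be a finite-dimensional $C^*$-Hopf algebra with Haar integrals $\ell\in H$ and $\eta\in H^*$. Then $S^2=\mathrm{id}$ and $\langle\eta,\ell\rangle\neq0$, both integrals are fixed by $S$, and their iterated coproducts are cyclically invariant. We recall the model from \cite{BMCA} and \cite[Section 3]{Me}.

Each edge carries a copy of $H$ and is assigned to its left or lower end point. To the two ends of an edge belong the representations $\sL^hk=hk$ and $\sL^hk=kS(h)$ of $H$. Their images are commutants of each other. The same holds for the representations $\sT^\alpha k=\langle\alpha,k_{(2)}\rangle k_{(1)}$ and $\sT^\alpha k=\langle\alpha,S(k_{(1)})\rangle k_{(2)}$ of $H^*$, which belong to its two sides. The vertex operator $A_v^h$ is the tensor product of the representations at the edge ends at $v$, taken in cyclic order, and the face operator $B_f^\alpha$ is defined dually. The operators $A_v=A_v^\ell$ and $B_f=B_f^\eta$ are commuting orthogonal projectors and do not depend on which edge is taken first. We set $G_x=A_xB_{f(x)}$.

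For any end and any side of an edge, one has
\begin{equation}\label{eq:average}
\sT^{\eta_{(1)}}\sL^h\sT^{S(\eta_{(2)})}=\langle\eta,h\rangle1,\qquad
\sL^{\ell_{(1)}}\sT^\alpha\sL^{S(\ell_{(2)})}=\langle\alpha,\ell\rangle1.
\end{equation}
For instance, with the first choices of $\sL$ and $\sT$, the first operator sends $k$ to $\langle\eta,h_{(2)}k_{(2)}S(k_{(3)})\rangle h_{(1)}k_{(1)}=\langle\eta,h\rangle k$. The other choices also use that $\eta$ is an $S$-invariant trace. The second identity is the first one for $H^*$.

\begin{proposition}\label{prop:kitaev}
The Kitaev model for $H$ is an anyon lattice of range $10$.
\end{proposition}

\begin{proof}
(K1) Let $e$ be the edge joining $x$ and $x'$, and let $e'$ be the common edge of $f(x)$ and $f(x')$. Exactly one of these faces borders $e$, and we let $\sT$ act on that side of $e$. Exactly one of $x,x'$ is an end of $e'$, and we let $\sL$ act at that end. Both commute with $G_z$ for $z\neq x,x'$.

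By \eqref{eq:average} we have $\sT^{\eta_{(1)}}A_x\sT^{S(\eta_{(2)})}=\langle\eta,\ell\rangle1$. Hence the operators $A_x\sT^\alpha$ have no common kernel, and dually neither have the operators $B_{f(x)}\sL^h$. If $x'=x+e_i$, then $\sL$ commutes with $A_x$, and we take $K=B_{f(x)}\sL^hA_x\sT^\alpha$. If $x'=x-e_i$, then $\sT$ commutes with $B_{f(x)}$, and we take $K=A_x\sT^\alpha B_{f(x)}\sL^h$. Here $h$ and $\alpha$ run over bases. The observation above gives (K1).

(K2) and (K3). Consider an expression $G'OG$, where $G,G'$ are products of vertex and face projectors and $O$ is supported on a set $\mathcal E$ of edges. Call a vertex or face {\em free} for $e\in\mathcal E$ if $e$ is its only edge in $\mathcal E$ and its projector occurs in both $G$ and $G'$. We can change $O$ without changing $G'OG$ in three ways.

(a) Suppose $e$ has a free vertex $v$, and the projector of its other vertex $w$ occurs in $G$. Write $A_v^h=\sL^{h_{(1)}}\sM^{h_{(2)}}$, where $\sL$ acts on $e$ and $\sM$ on the other edges. Since $\sM$ commutes with $O$,
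$$A_vOA_v=A_v^{\ell_{(1)}}OA_v^{S(\ell_{(2)})}A_v=\tilde OA_v,\qquad\tilde O=\sL^{\ell_{(1)}}O\,\sL^{S(\ell_{(2)})}.$$
The operator $\tilde O$ commutes with all $\sL^h$. Hence it acts on $e$ through the representation $\sL_w$ at the other end. With the analogous decomposition at $w$, one has $\sL_w^hA_w=\sM_w^{S(h)}A_w$. So $e$ can be removed from $\mathcal E$ at the price of adding the other edges at $w$.

(b) Dually, suppose $e$ has a free face, and the projector of its other face occurs in $G$. Then $e$ can be removed at the price of adding the other edges of the latter face.

(c) If $e$ has a free vertex and a free face, we average over both. By \eqref{eq:average} the result acts trivially on $e$, which is therefore removed at no price.

Let $\mathcal E$ be the set of edges that meet a rectangle $V$ with at least two rows. Remove the edges above its top row by (a), then the two outermost horizontal edges of this row by (c), and then its other horizontal edges by (b). What remains is the set of edges that meet $V$ without its top row. The other three sides are treated in the same way.

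For (K3) we shrink $V=R^{+2}$ to $R_0^{+2}$, which uses no projector of a site in $R_0$. This gives $GOG=GO_1G$ with $O_1$ supported in $R_0^{+3}$. We obtain $O_0$ by multiplying $O_1$ on the left by those factors of $G$ whose supports meet $R_0^{+3}$.

For (K2) we shrink $V$ to $\{x\}$. This never uses $x$ as a free vertex or $f(x)$ as a free face. We then remove the upper edge at $x$ by (a), and the left, lower and right edges, in this order, by (c). The remaining operator is a scalar.
\end{proof}

The weaker form of (K2) in which $G_x$ occurs on both sides is the usual condition of local topological order. It was proved for group algebras in \cite{CDH} and for Levin-Wen models in \cite{QW}.

\subsection{Levin-Wen models}

Let $\mathcal C$ be a unitary fusion category and $\Xi$ the direct sum of its simple objects. We use the Levin-Wen model with one tail per face, as in \cite{SZBV}, on the square lattice. The site $x$ carries $\Hom(1,\Xi^{\otimes5})$. Four legs point to its neighbours, and the fifth, the tail, points into $f(x)$. The projector $G_x$ requires that the labels match along the four edges of $f(x)$ and that the tail of $x$ is trivial, and then applies the plaquette projector. We use the following standard facts \cite{KKR,Kir}.
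\begin{compactenum}[(i)]
\item For a subgraph, the vectors whose labels match along its edges form the string-net space of the thickened subgraph, with a boundary point labelled $\Xi$ at each remaining leg. Imposing $G_x$ fills the face $f(x)$ and removes its tail.
\item Gluing a diagram onto a boundary circle involves only the vertices along that circle and commutes with the plaquette projectors of the other faces.
\item The string-net space of an annulus with boundary objects $\Xi_1,\Xi_2$ is $\bigoplus_J\Hom(\Xi_1,J)\otimes\Hom(J,\Xi_2)$, where $J$ runs over the simple objects of the Drinfeld centre. Annular diagrams at either boundary act as the direct sum of the full matrix algebras of the corresponding factors.
\end{compactenum}

\begin{proposition}\label{prop:lw}
The Levin-Wen model for $\mathcal C$ is an anyon lattice of range $10$.
\end{proposition}

\begin{proof}
(K3) By (i), the image of $G$ is the string-net space of an annulus, tensored with the spaces of the vertices inside and outside it. By (ii), $GOG$ commutes with the annular diagrams at the outer boundary. By (iii), it lies in the algebra generated by the annular diagrams at the inner boundary and the operators on the inner vertices. These are supported in $R_0^{+1}$.

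(K2) Take $R_0=\{x\}$. There are no inner vertices, and the inner boundary object is $\Xi$. The image of $G[R^{+r}]$ is the summand $J=1$. As $\Hom(1,\Xi)=\mathbb C$, the algebra just described acts on this summand by scalars.

(K1) Consider the six edges on the boundary of $f(x)\cup f(x')$. Decompose the space of their six vertices according to the set $\mu$ of those edges whose labels do not match. All $G_z$ preserve this decomposition, so we may treat each summand separately. Call the two inward tails, the halves of the middle edge and the halves of the edges in $\mu$ {\em loose} legs.

Embed the summand into the string-net space of the annulus along the six edges, by letting the loose legs end on the inner boundary and giving the edges in $\mu$ the trivial label. Then fuse the loose legs into a single tail at $x'$, by morphisms $\Xi^{\otimes k}\to\Xi$ from a basis. By semisimplicity, the resulting maps $K$ have no common kernel. By (i), their target is the image of $G_x$ on the vectors for which all seven edges match. If $z\neq x,x'$ and $f(z)$ has no edge in $\mu$, then $K$ commutes with $G_z$, since it does not affect loops along the boundary of $f(z)$. If $f(z)$ has an edge in $\mu$, then $G_z$ vanishes on the summand. Normalising on each summand gives (K1).
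\end{proof}

\section{The automaton}\label{sec:aut}

From now on we fix an anyon lattice of range $r$ and set
\begin{equation}\label{eq:const}
\kappa=20r,\qquad\nu=2(100+\kappa)(22+\kappa),\qquad m=27\nu^3,\qquad b=5^{3m}\kappa.
\end{equation}
Blocks of side $Q$ will simulate single sites, and $U$ steps will simulate one step, even in the presence of $m$ faults. The odd number $Q\geq100mb$ and the number $U\geq Q$ are fixed at the end of this section.

\subsection{The rule}

A {\bf word} is an element of $W=\ZZ_{4Q}^2\times\ZZ_U\times\ZZ_2$. Its last coordinate is its {\bf mode}. The word $(0,0,0,1)$ serves as the bit $1$, and all other words are read as the bit $0$.

Fix a Turing machine with a two-dimensional tape and one head that reads a braiding program from its tape, executes it in polynomial time and halts. It does so by walking to the relevant sites and requesting one unit move at a time. We regard it as a nearest-neighbour automaton with a fixed number of bits per site. A program {\bf fits} on $\ZZ_\Lambda^2$ if this torus provides enough tape.

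A register contains an {\bf address} $a\in W$, four words $u_1,\ldots,u_4$ and the bits of this machine. The {\bf basic functions} on words are the following sixteen: the constants $0$ and $1$, the equality test, the selection of one of two words by a bit, the mode, the three translations in \eqref{eq:toom} below, and eight functions $\pi_1,\ldots,\pi_8$ defined shortly. An {\bf instruction} tells a site to do one of the following:
\begin{compactitem}
\item stay idle,
\item copy a word $u_j$ of its own or of a specified neighbour into $u_i$,
\item apply a named basic function to $u_1,u_2,u_3$ and write the result into $u_i$,
\item write the measurement outcome $y$ into $u_i$,
\item request a move in a specified direction if $u_1=1$.
\end{compactitem}
There are fewer than $2^8$ instructions, and we number them. The automaton depends on a {\bf table} $\pi$ that assigns an instruction to each address and the idle instruction to all addresses of mode $1$. We let $\pi_j(a)$ be the $j$th binary digit of the number of $\pi(a)$.

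In each step, a site with address $a$ executes $\pi(a)$ and updates its machine bits. Its request is taken from $\pi(a)$ in mode $0$ and from the Turing machine in mode $1$. Its new address is given by Toom's rule
\begin{equation}\label{eq:toom}
\mathrm{maj}\big(a(x)+(0,0,1,0),\;a(x+e_1)+(-1,0,1,0),\;a(x+e_2)+(0,-1,1,0)\big),
\end{equation}
where $\mathrm{maj}(u,v,w)$ is $v$ if $v=w$ and $u$ otherwise. In a history of mode $\mu$, the {\bf correct address} of $x$ at time $t$ is the class of $(x,t,\mu)$ in $W$.

\begin{lemma}\label{lem:text}
The maps $f$ and $d$ are computed by a straight-line program in the basic functions whose text does not depend on $Q$, $U$ or $\pi$.
\end{lemma}

\begin{proof}
Compute the result of every instruction and select among them with the bits $\pi_j(a)$. Formula \eqref{eq:toom} and the Boolean rule of the Turing machine are fixed expressions in the basic functions.
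\end{proof}

\subsection{Controllers}

Divide the torus into {\bf blocks} $X$ of side $Q$, with centres $c_X$. {\bf Period} $T$ consists of the steps $(T-1)U<t\leq TU$. Each block has a {\bf controller}, whose {\bf territory} is the union of the nine blocks at distance at most $1$ from it. The controllers fall into $16$ classes according to their position modulo $4$. Only one class is active at a time, so active territories are disjoint. Active controllers follow the same sequence of instructions, and in each step at most one site of each active territory is not idle.

A controller stores words in the entries $u_4$ of distinct sites of its block. By copying along paths in the entries $u_1,u_2,u_3$, it can perform three {\bf elementary operations}. It can apply a basic function to words stored in its territory and store the result. It can store the outcome $y$ of a given site of its territory. It can use a stored bit to control a request between two given neighbours in its territory.

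A {\bf variable} is stored in $20m$ copies. In a {\bf voting round} the controller computes the most frequent word among the copies, with a fixed rule for ties. It does this $20m$ times from scratch, stores the results separately, and then overwrites the copies with them. There are three operations on variables:
\begin{compactitem}
\item A {\bf computation} applies a basic function copy by copy. It is followed by $m+1$ voting rounds.
\item A {\bf test} reads $y$ at a given site once for each copy. It is followed by $m+1$ voting rounds.
\item A {\bf transfer} computes the most frequent word among the copies and uses it to control a given request.
\end{compactitem}

\subsection{The program of a controller}

The controller of $X$ has variables that hold a simulated register content $s'(X)\in\Sigma$. If $d(s'(X))\neq0$, we say that $X$ {\bf requests} a move, and call the segment from $c_X$ to $c_X+Q\,d(s'(X))$ its {\bf corridor}. A period has three {\bf phases} I, II and III, which are built as follows.

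In a {\bf search}, the controller tests the sites of its block in a fixed order. It omits the centre, unless the phase is II and $X$ requests a move. If it finds no occupied site, the answer is ``none''. Otherwise, let $z$ be the first occupied site it finds. The controller tests all sites of its territory and answers $(z,z')$, where
\begin{compactenum}[(i)]
\item $z'$ is the nearest other site found occupied, with a fixed rule for ties, if there is one within distance $b$ of $z$,
\item $z'=c_X$, if there is none and $z\neq c_X$,
\item $z'$ is the end of the corridor, if there is none and $z=c_X$.
\end{compactenum}

An {\bf iteration} begins with $m+1$ searches. If they all give the same answer $(z,z')$, the controller requests the successive moves along the path from $z$ to $z'$ that runs first horizontally and then vertically. Otherwise it requests nothing. To keep the sequence of instructions fixed, it performs all possible transfers of its territory in turn, sufficiently often, with control variable $0$ for those it does not want.

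A {\bf turn} consists of $2Q^2$ iterations. In a {\bf sweep} each class takes one turn, and afterwards each controller tests its centre. The result of this test is its {\bf reading}. Each phase consists of $2m+1$ sweeps.

Phase III ends with a stage in which nothing is moved. Each controller computes the majority $y'(X)$ of its readings in this phase. It applies $f$ to $y'(X)$ and the simulated registers of its own and the neighbouring blocks. When all classes have done so, each controller replaces $s'(X)$ by the result.

The searches and paths need $O(\log Q)$ bit variables, since any Boolean function can be evaluated from its disjunctive normal form with a bounded number of additional variables. These variables are reset in each iteration. By Lemma \ref{lem:text}, the number of other variables does not depend on $Q$, $U$ or $\pi$. We may therefore fix $Q$ so large that all stored words fit into a block. The description above is then a finite list of instructions, in which the basic functions occur only by name. Its length is $U$, and it is the table $\pi$. This defines $W$, the functions $\pi_j$ and the automaton, without circularity.

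\section{Webs and runs}\label{sec:webs}

We now extract from a quantum history the data that can be renormalised. Let $Y$ and $F$ be sets of space-time points with $t\geq0$. Their union $\Omega$, with these labels, is called a {\bf web}. The points of $Y\setminus F$ are its {\bf charges}.

\begin{definition}\label{def:web}
A {\bf box} is a set $R\times[t_0,t_1]$, where $t_0<t_1$ and $R$ is a rectangle with $R^{+\kappa}$ small.
\begin{compactenum}
\item The box is {\bf isolated} if $\Omega$ does not meet $(R^{+\kappa}\setminus R)\times[t_0,t_1]$. Its {\bf ends} are the points of $\Omega$ in $R\times\{t_0,t_1\}$.
\item An isolated box is {\bf closed} if it has no ends. It has a {\bf lone end} if it has exactly one end and this end is a charge.
\item A {\bf reduction} of $\Omega$ is a web obtained by erasing the points in a closed box, finitely many times in succession.
\item The web is {\bf neutral} if none of its reductions, including $\Omega$ itself, has a box with a lone end.
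\end{compactenum}
\end{definition}

A closed box stays closed when other boxes are erased. We use boxes, and not connected components, because linked components need not have trivial total charge when the anyons are non-abelian.

\begin{definition}\label{def:run}
A {\bf run} of mode $\mu$ consists of register contents $s_t(x)$ and bits $y_t(x)$ for $t\geq0$, and a finite set $F$ of points with $t\geq1$, called {\bf bad}. We require for each $(x,t)\notin F$ with $t\geq1$:
\begin{compactenum}[\rm(R1)]
\item Equation \eqref{eq:rule} holds, and all addresses in $x^{+\kappa}$ are correct at time $t-1$.
\item If $y_t(x)=1$, there is a site $x'$ with $y_{t-1}(x')=1$ and $x'+d_t(x')=x$.
\item If $d_t$ vanishes on $x^{+\kappa}$, then $y_t(x)=y_{t-1}(x)$.
\end{compactenum}
The last requirement {\rm(R4)} is that the web formed by $Y=\{(x,t):y_t(x)=1\}$ and $F$ is neutral.
\end{definition}

In a run, a site is called occupied if $y_t(x)=1$.

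The {\bf parents} of $(x,t)$ are $(x,t-1)$, $(x+e_1,t-1)$ and $(x+e_2,t-1)$. For a set $N$, let $D(N)$ be the smallest set that contains the points of $N$ with $t\geq1$ and every point with two parents in $D(N)$. Let $\overline N$ be the set of points of $D(N)^{+\kappa}$ with $t\geq1$. Induction on $t$ gives the following.

\begin{lemma}\label{lem:address}
If all addresses are correct at time $0$ and \eqref{eq:rule} holds outside $N$, then all addresses outside $D(N)$ are correct.
\end{lemma}

Fix a finite set of faults, and start the automaton in mode $0$ with correct addresses. Resolve its evolution by specifying the initial eigenvalues of all $G_x$, a Kraus operator for each gate, and basis vectors for the registers and the environment after each gate. We call such a choice a {\bf branch}. It determines $s$, $y$ and operators $\psi_t$ on the quantum sites that describe the evolution up to time $t$. Here $\psi_0$ is the projector for the chosen initial eigenvalues. The Kraus operators of the evolution of the quantum sites are linear combinations of these operators. A branch that is non-zero at some time has a continuation that is non-zero at all times, and we only consider such branches.

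\begin{proposition}\label{prop:branch}
Let $N$ be the $\kappa$-neighbourhood of the faults, and suppose that $F=\overline N$ is finite. Then every branch defines a run $(s,y,F)$. For each reduction $\Omega_1$ of its web, there are non-zero operators $\phi_t$ such that $\phi_0=\psi_0$, such that $\phi_t$ is proportional to $\psi_t$ at all times after the last erased point, and such that
\begin{compactenum}[\rm(a)]
\item $G_x\phi_t=\phi_t$ if $(x,t)\notin\Omega_1$, and $G_x\phi_t=0$ if $(x,t)$ is a charge of $\Omega_1$,
\item $\phi_t=O_t\phi_{t-1}$, where $O_t$ is a product of operators, each supported within distance $5r$ of a point of $\Omega_1$ at time $t-1$ or $t$.
\end{compactenum}
\end{proposition}

\begin{proof}
1. Property (R1) follows from Lemma \ref{lem:address}. Near a point outside $F$, there are no faults in the current or the previous step. Requests there are at distance at least $4Q$ from each other and are therefore executed. Hence (R2) follows from (K1), and (R3) holds because the projectors commute.

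2. For the web $\Omega$ itself we take $\phi_t=\psi_t$, and (a) is clear. Let $\Omega[t]$ be the set of sites that belong to $\Omega$ at time $t-1$ or $t$. A move from a site outside $\Omega[t]$ acts as the identity, because its source is empty and no other move is executed nearby. We omit these moves. A projector $G_x$ with $x$ at distance more than $2r$ from $\Omega[t]$ commutes with all remaining factors, acts as the identity and can be omitted too. This gives (b).

3. Suppose $\phi_t$ is given for a reduction, and let $R\times[t_0,t_1]$ be an isolated box of it. By (b), the evolution from time $t$ to time $t'$ within $[t_0,t_1]$ factors as $I_{t',t}E_{t',t}$. Here $I_{t',t}$ is supported in $R^{+5r}$ and $E_{t',t}$ outside $R^{+14r}$. Put $G=G[R^{+6r}]$, which commutes with $E_{t',t}$.

If the box has a lone end $(x,t_1)$, then (a) and (K2) give
$$\phi_{t_1}=E_{t_1,t_0}\,(1-G_x)\,G[R^{+6r}\setminus\{x\}]\,I_{t_1,t_0}\,G\,\phi_{t_0}=0,$$
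a contradiction. A lone end at time $t_0$ is excluded by the adjoint of (K2).

Suppose the box is closed. If it contains points of the web, we may decrease $t_1$ until it directly follows the last of them. By (K2) we have $GI_{t_1,t_0}G=cG$. Hence $\phi_{t_1}=cE_{t_1,t_0}\phi_{t_0}$ and $c\neq0$. Define $\phi'_t=\phi_t$ for $t\leq t_0$, $\phi'_t=E_{t,t_0}\phi_{t_0}$ for $t_0\leq t\leq t_1$, and $\phi'_t=c^{-1}\phi_t$ for $t\geq t_1$. These operators satisfy (b) for the web with the box erased. For $t_0\leq t\leq t_1$ we have
$$G\phi'_t=\phi'_t,\qquad\phi'_t=c^{-1}G\,I_{t_1,t}\,\phi_t.$$
The first identity gives (a) for $x\in R^{+6r}$. The second gives it for all other $x$, since then $G_x$ commutes with $GI_{t_1,t}$. Induction on the number of erasures proves the proposition, including (R4).
\end{proof}

\section{Renormalisation}\label{sec:renorm}

This section is purely combinatorial. Let $(s,y,F)$ be a run of mode $0$ with web $\Omega$, on a torus whose side is a multiple of $4Q^2$. We assume that $(s_0,y_0)$ {\bf encodes} a pair $(s'_0,y'_0)$ with correct addresses on the torus of blocks. This means that at time $0$ the copies of each variable agree, the simulated registers hold $s'_0$, and the occupied sites are the centres $c_X$ with $y'_0(X)=1$. For $T\geq1$, define $s'_T(X)$ and $y'_T(X)$ by the most frequent words among the copies of the corresponding variables at time $TU$.

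A point $(X,T)$ with $T\geq1$ is {\bf crowded} if more than $m$ bad points lie in the blocks and periods within distance $9$ of it. The set of crowded points is denoted $F^\sharp$. When $X$ is fixed, $\NN_j$ denotes the set of blocks within distance $j$ of $X$, and also their union.

\subsection{Reliability of the controllers}

An operation is {\bf spoiled} if a bad point lies in the territory of its controller while it is performed.

\begin{lemma}\label{lem:reliable}
Suppose $(X,T)$ is not crowded. During the periods $T-1,T,T+1$, each variable of a controller in $\NN_8$ has, between its assignments, a {\bf value} that is held by all but $2m$ of its copies. Computations on these variables give the correct value. Tests and transfers are correct unless they are spoiled. In particular, $s'$ and $y'$ satisfy \eqref{eq:rule} at $(X,T)$.
\end{lemma}

\begin{proof}
By (R1), every site follows the table except at bad points. A bad point changes at most one stored word and spoils at most one elementary operation. So it affects at most two copies in a voting round or in a copywise application of a function.

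If all but $8m$ copies agree before a voting round, their common word keeps a strict majority during the vote, and all unaffected copies receive it. One of the $m+1$ rounds of an assignment is free of bad points, and after it all copies agree. Since each variable is assigned in each period, the values exist. In a computation, at most $3\cdot2m+2m=8m$ copies are wrong before the voting, so the value is correct. During an unspoiled test, $y$ is constant on the territory by (R3). The claim for transfers is clear.
\end{proof}

We call $(X,T)$ {\bf good} if it is not crowded and at most one block of $\NN_8$ requests a move in period $T$. A sweep is {\bf quiet} if no bad point lies in $\NN_9$ during it, and its last step is then a {\bf quiet time}. If $(X,T)$ is good, each phase of the periods $T-1,T,T+1$ has at least $m+1$ quiet sweeps. Time $0$ counts as a quiet time in phase III of period $0$.

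\begin{lemma}\label{lem:quiet}
Let $(X,T)$ be good. At a quiet time in the periods $T-1,T,T+1$, all occupied sites in $\NN_7$ are centres. At a quiet time in phase II of period $T$, the centre of a requesting block in $\NN_7$ is empty.
\end{lemma}

\begin{proof}
Only controllers in $\NN_8$ act on $\NN_7$. In a quiet sweep their searches are correct, and those of one iteration agree. By (R2), the moves from $z$ to $z'$ empty $z$ and leave no newly occupied site other than $z'$. Moreover, $z'$ was occupied before or is a centre. So no iteration leaves a newly occupied site that is not a centre.

Give an occupied centre the weight $1$ and other occupied sites the weight $2$. Each iteration with an answer $(z,z')$ lowers the weight of the block of its controller. Hence no eligible site of this block is occupied at the end of the turn. Later in the sweep, its centre can be refilled only through the corridor of an adjacent block. If the block itself requests a move, there is no such corridor.
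\end{proof}

\subsection{Confinement of the web}

The next lemma shows that charges created by a few bad points are never taken on a long path, unless they are close to an older charge.

\begin{lemma}\label{lem:confine}
Let $(X,T)$ be good, and let $t_0$ be a quiet time in phase III of period $T-1$ or in phase II or III of period $T$. Let $I$ be the interval from $t_0$ to the end of phase I of period $T+1$. Let $A_0$ consist of the sites at distance at least $5Q$ from $c_X$ and the centres occupied at time $t_0$. If a block of $\NN_8$ with centre in $A_0$ requests a move in period $T$, let $A$ be the union of $A_0$ and its corridor. Otherwise let $A=A_0$.

Then there are a number $\rho\leq Q/10$ and rectangles of diameter at most $b$, called {\bf islands}, which have distance more than $\kappa$ from each other and from $A^{+\rho}$, such that during $I$ the web lies in the union of $A^{+\rho}$ and the islands. There are no islands if $\NN_9$ has no bad points in the periods $T-1,T,T+1$.
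\end{lemma}

\begin{proof}
1. Mark the sites of the bad points in $\NN_9$ during these three periods, and the source and target of each spoiled transfer of a controller in $\NN_8$. At most $3m$ sites are marked. Hence there is a $\sigma\leq9mb$ such that no marked site has distance in $(\sigma,\sigma+3b]$ from $A$. Put $\rho=\sigma+b$.

Partition the marked sites outside $A^{+\sigma}$ into clusters as follows. Start with singletons and $\delta=0$. While two clusters have distance at most $3\delta+\kappa$, merge them and replace $\delta$ by $5\delta+\kappa$. In the end, all clusters have diameter at most $\delta\leq b$. The islands are their bounding rectangles. They have distance more than $\delta+\kappa$ from each other and more than $b$ from $A^{+\rho}$.

2. We prove the containment by induction over the iterations, together with the following claim: between iterations, every occupied site is marked or lies in $A^{+\sigma}$. Both hold at time $t_0$ by Lemma \ref{lem:quiet}. Only sites outside $A$ matter, and only controllers in $\NN_6$ act on them.

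By (R2) and Lemma \ref{lem:reliable}, an unmarked site outside $A$ can become occupied only while it lies on the path chosen by a controller. Unless it is the end of this path, the next transfer along the path empties it, because that transfer is not spoiled. It therefore suffices to show that each chosen path lies in an island or in $A^{+\rho}$, and that its end is marked or lies in $A^{+\sigma}$.

3. Let $(z,z')$ be the common answer of the $m+1$ searches. One of them is not spoiled. During that search, $y$ is constant on the territory, all occupied sites are marked or in $A^{+\sigma}$, and the answer is correct.

Suppose $z$ lies in an island $R$. By the induction hypothesis, the box over $R$ from $t_0$ to a time in this search is isolated. It has no end at time $t_0$. By (R4), $z$ is not a lone end, so $R$ contains a second occupied site. It is within distance $\delta$ of $z$, and all occupied sites outside $R$ are further away. Hence $z'$ is an occupied site of $R$. It is marked, and the path lies in $R$.

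Suppose $z\in A^{+\sigma}$. In case (i) of the search, the path lies in $A^{+\rho}$ and $z'$ is occupied, as required. In case (iii), $z$ is a centre in $A^{+\sigma}$ and hence in $A_0$, so the corridor lies in $A$. In case (ii) the path stays in $A^{+\sigma}$. Indeed, if $z$ is within distance $\sigma$ of a centre or corridor in $A$, then the $\sigma$-neighbourhood of the latter is a rectangle that contains $z$ and the centre of its block. Otherwise some coordinate of $z-c_X$ has absolute value at least $5Q-\sigma$. For the centre of its block this coordinate has the same sign and absolute value at least $5Q$, and the path is monotone.
\end{proof}

\begin{lemma}\label{lem:centres}
Let $(X,T)$ be good and $X'\in\NN_1$.
\begin{compactenum}
\item In Lemma \ref{lem:confine}, let $t_1>t_0$ be a quiet time in $I$. Then $R\times[t_0,t_1]$ is closed for each island $R$. If $c_{X'}$ is occupied at time $t_1$, it lies in $A$. If it is occupied at time $t_0$ and does not lie on a corridor in $A$, it is occupied at time $t_1$.
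\item At every quiet time $t$ in phase II or III of period $T$, one has $y_t(c_{X'})=y'_T(X')$.
\end{compactenum}
\end{lemma}

\begin{proof}
1. By Lemma \ref{lem:quiet}, the box over an island has at most one end, which is a charge at a centre at time $t_1$. By (R4) it has none. Hence an occupied centre $c_{X'}$ lies in $A^{+\rho}$ and therefore in $A$. In the last case, the box $c_{X'}^{+\rho}\times[t_0,t_1]$ is isolated and has exactly one end at time $t_0$. By (R4) it has an end at time $t_1$, which must be the centre.

2. Let $t_0$ be the first quiet time of phase II. By Lemma \ref{lem:quiet}, a corridor in $A$ starts at distance at least $5Q$ from $c_X$ and does not contain $c_{X'}$. By 1, the value $y_t(c_{X'})$ is the same at all quiet times in $I$. At least $m+1$ of the $2m+1$ readings in phase III give this value.
\end{proof}

\subsection{The renormalised run}

A web $\Omega'_1$ on the torus of blocks {\bf covers} a web $\Omega_1$ if the following holds for each point of $\Omega_1$, in block $X$ and period $T$, say. Either $(X,T)\in\Omega'_1$, or the point lies in phase I or II and $(X',T-1)\in\Omega'_1$ for a block $X'$ within distance $1$ of $X$.

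\begin{theorem}\label{th:renorm}
Suppose $F'=\overline{F^\sharp}$ is finite. Suppose also that $s'_0$ has mode $0$, or that $F^\sharp=\emptyset$ and $s'_0$ has mode $1$ and contains the Turing machine with a braiding program. Then $(s',y',F')$ is a run, and every reduction of its web $\Omega'$ covers a reduction of $\Omega$.
\end{theorem}

\begin{proof}
1. Property (R1) follows from Lemmas \ref{lem:reliable} and \ref{lem:address}. In mode $0$, blocks with correct addresses that request moves are at least $4Q$ blocks apart. In mode $1$ there is only one head. Hence, if $(X,T)\notin F'$, then $(X,T)$ is good, and so is $(X,T-1)$ if $T\geq2$.

Let $(X,T)\notin F'$. Choose quiet times $t_0$ in phase III of period $T-1$ and $t_1$ in phase II of period $T$. By Lemma \ref{lem:centres}, 2, the occupation of the centres in $\NN_1$ at these times is given by $y'_{T-1}$ and $y'_T$. If $y'_T(X)=1$, then $X$ requests no move by Lemma \ref{lem:quiet}, and $c_X\in A$ by Lemma \ref{lem:centres}, 1. So $c_X$ was occupied at time $t_0$, or it is the end of a corridor whose start was. This is (R2). If no block of $\NN_8$ requests a move, the same lemma gives (R3).

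2. We construct a reduction of $\Omega$ covered by $\Omega'$. Erase the closed boxes over islands from Lemma \ref{lem:centres}, for all good $(X,T)$ and all choices of $t_0,t_1$. Since $F$ is finite, there are finitely many.

Consider a point of $\Omega$ in block $X$ and period $T$ that violates the covering condition. Then $T\geq1$ and $(X,T)\notin\Omega'$. If the point lies in phase III, choose a quiet time $t_0$ in phase II. Otherwise choose $t_0$ in phase III of period $T-1$, when all centres of $\NN_1$ are empty. In both cases $c_X\notin A$, so $A^{+\rho}$ does not meet the block $X$. The point therefore lies in an island. It is erased with the box that ends at a quiet time in phase I of period $T+1$.

The resulting reduction $\Omega_1$, together with $\Omega'_1=\Omega'$, also has the following property.
\begin{compactitem}
\item[$(*)$] If $(X,T)$ is a charge of $\Omega'_1$ and $t$ is a quiet time for $X$ in phase III of period $T$, then $(c_X,t)$ is a charge of $\Omega_1$ and its only point in block $X$ at time $t$.
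\end{compactitem}
Indeed, this holds in $\Omega$ by Lemmas \ref{lem:quiet} and \ref{lem:centres}. If one of the erased boxes contained $(c_X,t)$, its part up to time $t$ would have a lone end in $\Omega$.

3. Suppose a reduction $\Omega'_1$ of $\Omega'$ covers a reduction $\Omega_1$ of $\Omega$ and $(*)$ holds. Let $R'\times[T_0,T_1]$ be an isolated box of $\Omega'_1$. Let $R$ be the union of the blocks in $R'^{+1}$, and let $t_i$ be a time in phase III of period $T_i$. Then $R^{+\kappa}$ is small and lies in the blocks of $R'^{+2}$.

A point of $\Omega_1$ in $R^{+\kappa}\times[t_0,t_1]$ is covered by a point of $\Omega'_1$ in $R'^{+3}\times[T_0,T_1]$. The latter lies over $R'$, so the former lies over $R$. Hence $R\times[t_0,t_1]$ is isolated. Since $t_0$ and $t_1$ lie in phase III, its ends lie in the blocks and periods of the ends of $R'\times[T_0,T_1]$.

If $R'\times[T_0,T_1]$ is closed, then so is $R\times[t_0,t_1]$, and we erase both. Every point of $\Omega_1$ covered by an erased point of $\Omega'_1$ is erased. No point is erased in the block and period of a remaining point of $\Omega'_1$. So the covering condition and $(*)$ persist. By induction, they can be achieved for every reduction of $\Omega'$.

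If $R'\times[T_0,T_1]$ has a lone end $(X,T_i)$, choose $t_i$ quiet for $X$. By $(*)$, the box $R\times[t_0,t_1]$ has a lone end in $\Omega_1$. This contradicts (R4) for $\Omega$. Hence $\Omega'$ is neutral.
\end{proof}

\section{Sparsity of faults}\label{sec:sparse}

It remains to show that the operations $N\mapsto\overline N$ and $F\mapsto F^\sharp$, applied alternately, remove all faults with high probability. A {\bf cube} $B(z,j)=z^{+j}$ in space-time is specified by its centre $z$ and its radius $j\geq1$. The {\bf weight} $w(\mathcal S)$ of a finite set of cubes is the sum of their radii. Walks and connected sets refer to steps of length $1$.

\begin{definition}
A random finite set $\BB$ of cubes is {\bf $q$-sparse} if $\mathbb P(\mathcal S\subset\BB)\leq q^{w(\mathcal S)}$ for every finite set $\mathcal S$ of cubes. It has {\bf horizon} $t$ if all centres have times in $[0,t]$.
\end{definition}

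\begin{lemma}\label{lem:select}
Let $\BB$ be $q$-sparse. Suppose that for each point $z$ and $j\geq1$ certain sets $\mathcal S$ of cubes are called witnesses for $(z,j)$, and that their values $q^{w(\mathcal S)}$ sum to at most $\epsilon^j$. Suppose witnesses for $(z,j)$ and $(z',j')$ are disjoint whenever $B(z,aj)$ and $B(z',aj')$ are, and that only finitely many pairs have a witness in $\BB$. Then there is an $\epsilon^{1/(2a+\kappa)}$-sparse set of cubes $B(z,(2a+\kappa)j)$, indexed by some of these pairs, that covers $z^{+\kappa}$ for all of them.
\end{lemma}

\begin{proof}
Go through these pairs in order of decreasing $j$, and keep a pair if $B(z,aj)$ is disjoint from the cubes kept before. The enlarged cubes have the covering property. If given pairs $(z_i,j_i)$ are all kept, they have disjoint witnesses in $\BB$. This has probability at most $\prod_i\epsilon^{j_i}$.
\end{proof}

\begin{lemma}\label{lem:tree}
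Let $N$ be the union of a set $\BB$ of cubes in $\ZZ^2\times\ZZ$. Every $z\in D(N)$ lies in a connected set $\Gamma$ that contains the centres of a finite set $\mathcal S\subset\BB$ with $|\Gamma|\leq50\,w(\mathcal S)$.
\end{lemma}

\begin{proof}
Join each point of $D(N)\cap N$ to one cube that contains it. Join each other point of $D(N)$ to two of its parents in $D(N)$. Let $\mathcal G_t$ be the resulting graph on the cubes and the points with time at most $t$.

Define $\lambda_1=-x_1$, $\lambda_2=-x_2$ and $\lambda_3=x_1+x_2+t$ on points $(x_1,x_2,t)$, so that their sum is the time. A point outside $N$ has the value $\lambda_i$ of one of its two chosen parents, and the other has no larger value. For a cube, set $\lambda_i(B(c,j))=\lambda_i(c)+4j$. This exceeds the value at each of its points by at least $j$.

Let $K$ be a component of $\mathcal G_t$. If $K$ is a single cube, assume that this cube contains a point with time $t+1$. For three vertices $v_1,v_2,v_3$ of $K$, called poles, put $\varphi=\sum_i\lambda_i(v_i)-t+1$. We claim that there are a set $\mathcal S$ of cubes of $K$ and a connected set $\Gamma$, containing the poles and $\mathcal S$, with
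\begin{equation}\label{eq:tree}
|\Gamma|+1+3\varphi\leq50\,w(\mathcal S).
\end{equation}
Here cubes are represented in $\Gamma$ by their centres. The lemma is the case $v_1=v_2=v_3=z$.

For a single cube of radius $j$ we have $\varphi\leq13j+2$, and \eqref{eq:tree} holds with $|\Gamma|=1$. Otherwise we use induction on $t$. Replace each pole $v_i$ at time $t$ by its cube, or by a chosen parent with the same value of $\lambda_i$. Let $J$ be the sum of the radii used in these replacements. Then $\sum_i\lambda_i(v_i)$ grows by at least $J$, and at most $3+J$ points connect the old poles to the new ones.

The components of $\mathcal G_{t-1}$ in $K$ are connected through points at time $t$, which we call forks. Choose a tree of $k$ components and $k-1$ forks that contains the new poles, and regard both as its nodes. Each of its $2(k-1)$ edges corresponds to a parent, at time $t-1$. The $i$th pole of a node is the new $v_i$ if the node contains it. Otherwise it is the parent on the edge that leads towards $v_i$. For each $i$, every edge is used once. So the values $\lambda_i$ of the $i$th poles, summed over all nodes and all $i$, give the sum for the new poles plus $2(k-1)(t-1)$. Each fork contributes at most $t$. For the numbers $\varphi_1,\ldots,\varphi_k$ of the components at time $t-1$, this yields
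$$\varphi_1+\ldots+\varphi_k\geq\varphi+J+1.$$
A component that is a single cube is joined to a point at time $t$, so the induction hypothesis applies to all components. It gives disjoint sets $\mathcal S_l$ and connected sets $\Gamma_l$. Let $\mathcal S$ be the union of the $\mathcal S_l$, and let $\Gamma$ consist of the $\Gamma_l$, the forks and the connecting points. Then $|\Gamma|+1\leq\sum_l(|\Gamma_l|+1)+3+J$, and \eqref{eq:tree} follows.
\end{proof}

Consider the sets of cubes of weight $w$ whose centres lie on a walk with at most $200w$ points and a given start. Each is described by a sequence of at most $201w$ symbols, which make a step, create a cube or increase its radius. So their number is at most $C_1^w$, for an absolute constant $C_1$.

\begin{lemma}\label{lem:closure}
Let $\BB$ be $q$-sparse with horizon $t$ on a torus of side $L$, let $N$ be its union, and let $C_1q\leq1/2$. There is a $(C_1q)^{1/(100+\kappa)}$-sparse set of cubes, with horizon $t+L$ and radii at most $\kappa L$, that covers $\overline N$ outside an event of probability at most $2(t+1)L^2(C_1q)^{L/200}$.
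\end{lemma}

\begin{proof}
For $j\leq L/100$ and $z$ with time in $[0,t+L]$, a witness for $(z,j)$ is a set of weight $j$ whose centres lie in a connected set that contains $z$ and has at most $50j$ points. A connected set $\Gamma$ is traversed by a walk with at most $2|\Gamma|$ points. So Lemma \ref{lem:select} applies with $a=50$ and $\epsilon=C_1q$.

Given $z\in D(N)$, lift to the plane and apply Lemma \ref{lem:tree}. If $w=w(\mathcal S)\leq L/100$, then $\Gamma$ projects injectively, and $z$ has a witness in $\BB$. Otherwise cut a walk through $\Gamma$ into at most $200w/L$ pieces with at most $L$ points. Each piece projects injectively, and one of them carries a weight of at least $L/200$. We may assume that it starts at a centre. The probability that such a piece exists is at most $(t+1)L^2\sum_{w\geq L/200}(C_1q)^w$.
\end{proof}

\begin{lemma}\label{lem:crowded}
There is a constant $C_2$ with the following property. Let $\BB$ be $q$-sparse with union $F$, and let $C_2q\leq1/2$. Then $F^\sharp$ is covered by a $(2C_2q)^{\nu/(22+\kappa)}$-sparse set of cubes with centres in $F^\sharp$.
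\end{lemma}

\begin{proof}
The region that decides whether $(X,T)$ is crowded has at most $V=19^3Q^2U$ points. At most $(27V)^j$ cubes of radius $j$ meet it. So there are at most $C_2^w$ sets of such cubes with weight $w$, where $C_2=54V$. A set of weight $w$ covers at most $27w^3$ points. By \eqref{eq:const}, the cubes of $\BB$ that meet the region of a crowded point have weight at least $\nu$.

A witness for $((X,T),j)$ is a set of cubes that meet the region and have weight in $[j\nu,(j+1)\nu)$. As $Q,U\geq\nu$, their centres lie in blocks and periods within distance $11j$ of $(X,T)$. Lemma \ref{lem:select} applies with $a=11$ and $\epsilon=(2C_2q)^\nu$.
\end{proof}

Let $L$ be a multiple of $4Q^{n+1}$. Let $N^0$ be the $\kappa$-neighbourhood of the faults, and define $F^k=\overline{N^k}$ and $N^{k+1}=(F^k)^\sharp$. These sets depend only on the faults.

\begin{proposition}\label{prop:sparse}
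There are constants $p_0,\beta,\gamma,C_3>0$ such that, for noise of rate $p\leq p_0$ in the steps $1,\ldots,t$, the following holds outside an event of probability at most $tL^\beta\exp(-2^n)$. The set $N^n$ is empty. For $k<n$, the set $F^k$ has no points after time $U^{-k}(t+L^\beta)$ and is covered by a $(C_3p^\gamma)^{2^k}$-sparse set of cubes.
\end{proposition}

\begin{proof}
The cubes of radius $\kappa$ around the faults are $q_0$-sparse with $q_0=p^{1/\kappa}$. Apply Lemmas \ref{lem:closure} and \ref{lem:crowded} alternately. Outside the exceptional events of Lemma \ref{lem:closure}, $N^k$ is covered by a $q_k$-sparse set and $F^k$ by a $(C_1q_k)^{1/(100+\kappa)}$-sparse set. By the choice of $\nu$ we have $q_{k+1}=Cq_k^2$ for a constant $C\geq C_1$. For small $p_0$, all hypotheses of the lemmas hold and
$$Cq_k=(Cq_0)^{2^k}\leq\exp(-2^k).$$
The horizons satisfy $t_{k+1}\leq(t_k+(\kappa+1)L)/U+11$. Since $U^n\leq L^{\log U/\log Q}$, the number $U^k(t_k+(\kappa+1)L)$ exceeds $t$ by at most a fixed power of $L$.

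The torus at level $k$ has side at least $4Q^{n-k+1}\geq200\cdot2^{n-k}$. So the exceptional event at this level has probability at most $2(t_k+1)L^2\exp(-2^n)$. The set of cubes at level $n$ is non-empty with probability at most $2(t_n+1)L^2q_n$. Adding these bounds proves the claim.
\end{proof}

\section{The protected space and braiding under noise}\label{sec:main}

Let $n\geq1$, and let $L$ be a multiple of $4Q^{n+1}$. Take a braiding program from $Z_0$ to $Z$ that fits on the torus of side $L/Q^n$, and let $T_*$ be its running time on the Turing machine. Write the machine and the program into registers on this torus, with correct addresses of mode $1$. Encode these registers $n$ times as in Section \ref{sec:renorm}, each time with correct addresses of mode $0$. This defines the initial registers on $\ZZ_L^2$. They do not depend on the quantum state.

\begin{theorem}\label{th:main}
For every anyon lattice there are $p_0,\beta>0$ such that the automaton of Section \ref{sec:aut}, with these initial registers, has the following property. Let noise of rate at most $p_0$ act in the steps $1,\ldots,t$, and let $t_*\geq\max(t+L^\beta,U^nT_*)$ be a multiple of $U^n$. Then, for a set of faults outside an event of probability at most $tL^\beta\exp(-2^n)$, the evolution $\Phi$ of the quantum sites up to time $t_*$ maps states $\omega$ on $\HH(Z_0)$ to states on $\HH(Z)$, and
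$$\mathrm{tr}\big(O\,\Phi(\omega)\big)=\mathrm{tr}\big(O\,\Phi_{\rm id}(\omega)\big)\qquad\text{for all }O\in\MM(Z).$$
This applies to the Kitaev model of every finite-dimensional $C^*$-Hopf algebra and to the Levin-Wen model of every unitary fusion category.
\end{theorem}

\begin{proof}
1. Fix a set of faults outside the event of Proposition \ref{prop:sparse}, and a branch whose initially occupied sites lie in $Z_0$. Proposition \ref{prop:branch} and Theorem \ref{th:renorm} give runs $(s^k,y^k,F^k)$ with webs $\Omega^k$ for $0\leq k\leq n$, where $F^n=\emptyset$. At level $n$ the Turing machine executes the program without error. Let $Z(T)$ be the set of positions of the points of the program at time $T$. By (R2), the points of $\Omega^n$ at time $T$ lie in $Z(T)$.

Increase $\beta$ so that, at every level, all bad points precede the time corresponding to $t_*$ by more than $\kappa$ periods. By Lemmas \ref{lem:quiet} and \ref{lem:centres}, applied at each level, the occupied sites at time $t_*$ are exactly the centres of the occupied sites of level $n$. These are far apart and no level requests further moves, so they remain the occupied sites at all later times. In particular, $V=\psi_{t_*}$ satisfies $V=\Pi_ZV$, and no closed box contains a point of $\Omega^0$ with time at least $t_*$.

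2. Apply the last statement of Theorem \ref{th:renorm} from level $n$ downwards. We obtain reductions of $\Omega^{n-1},\ldots,\Omega^0$, the first covered by $\Omega^n$ and each further one by its predecessor. A point $(x,\tau)$ of the last reduction lies within distance $2Q^n$ in space and $2U^n$ in time of a point of $\Omega^n$. The points of the program move at most one unit per step of level $n$. Hence
\begin{equation}\label{eq:tube}
x\in Z(\lfloor\tau/U^n\rfloor)^{+5Q^n}.
\end{equation}
Let $\phi_\tau$ be the operators of Proposition \ref{prop:branch} for this reduction. By 1, $V$ is proportional to $\phi_{t_*}$.

3. Let $\tau_i$ be the time at which stage $i$ ends, a multiple of $U^n$, and let $\tau_0=0$. Let $V'$ be a Kraus operator of the ideal process on $\HH(Z_0)$. Write $V'_i=M_iV'_{i-1}$ for its part up to stage $i$, with $V'_0=\Pi_{Z_0}$. We claim that
\begin{equation}\label{eq:compare}
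\phi_{\tau_i}V_i'^*=E_i\Pi_{Z_i}\qquad\text{with $E_i$ supported in }Z_i^{+(5Q^n+r)}.
\end{equation}
This holds for $i=0$. For $z\in Z_i$, let $R_z$ be the $6Q^n$-neighbourhood of the segment of stage $i$ if this segment ends at $z$, and of $z$ otherwise. These rectangles have mutual distance at least $8Q^n$. By \eqref{eq:tube} and Proposition \ref{prop:branch}, we have $\phi_{\tau_i}=O'\phi_{\tau_{i-1}}$ with $O'$ supported in their union. Since $M_i\Pi_{Z_{i-1}}=\Pi_{Z_i}M_i\Pi_{Z_{i-1}}$, the induction hypothesis gives
$$\phi_{\tau_i}V_i'^*=O'E_{i-1}\Pi_{Z_{i-1}}M_i^*\,\Pi_{Z_i}=E\,\Pi_{Z_i}.$$
Here $E$ can be chosen with support in $\bigcup_zR_z$, because the factors of $\Pi_{Z_{i-1}}$ away from the segment commute with $M_i^*$ and are absorbed by $\Pi_{Z_i}$.

Put $R_{0,z}=z^{+5Q^n}$. By \eqref{eq:tube}, the operator $E\Pi_{Z_i}$ is unchanged by multiplication with $G[R_z^{+r}\setminus R_{0,z}]$ on either side. Write $E$ as a sum of products of operators on the rectangles $R_z$, and apply (K3) to each factor. This proves \eqref{eq:compare}.

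Now add a last stage without moves that ends at $t_*$. Since $V=\Pi_ZV$, we may take $R_{0,z}=\{z\}$ in this stage. It follows that
\begin{equation}\label{eq:local}
VV'^*=\Pi_ZE\,\Pi_Z\qquad\text{with $E$ supported in }Z^{+r}.
\end{equation}

4. By linearity, $V=\Pi_ZV$ and \eqref{eq:local} hold for all Kraus operators $V$ of $\Phi$ on $\HH(Z_0)$. Every $O\in\MM(Z)$ therefore commutes with $VV'^*$. Since $\sum V^*V=\sum V'^*V'=\Pi_{Z_0}$, we obtain
$$\sum_VV^*OV=\sum_{V,V'}V^*O\,VV'^*\,V'=\sum_{V,V'}V^*\,VV'^*\,OV'=\sum_{V'}V'^*OV'.$$
This is the claimed identity. The last statement follows from Propositions \ref{prop:kitaev} and \ref{prop:lw}.
\end{proof}

For the empty program the theorem concerns the protected space. In this case the lattice also stays close to its vacuum while the noise acts.

\begin{corollary}\label{cor:memory}
Let $Z_0=\emptyset$. Outside an event of probability at most $tL^\beta\exp(-2^n)$, the channel $\Phi$ is the identity on the protected space. For small $p_0$, there is a constant $C_4$ such that any given site is found occupied in any given step with probability at most $C_4p^\gamma+tL^\beta\exp(-2^n)$.
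\end{corollary}

\begin{proof}
The first claim holds because $\MM(\emptyset)=\End(\HH(\emptyset))$. For the second, consider a point of $\Omega^k$ in block $X$ and period $T$. By part 2 of the proof of Theorem \ref{th:renorm}, either $\Omega^{k+1}$ has a point within distance $1$ of $(X,T)$, or the point lies in an island. In the latter case $F^k$ has a point within $9$ blocks and periods. As $\Omega^n=\emptyset$, a given point can belong to $\Omega^0$ only if, for some $k<n$, the set $F^k$ meets a prescribed region of bounded size. By Proposition \ref{prop:sparse}, this has probability $O(\sum_k(C_3p^\gamma)^{2^k})$ outside the exceptional event.
\end{proof}

The noise-free steps in Theorem \ref{th:main} are not needed to obtain the result of a computation.

\begin{corollary}\label{cor:read}
Let the noise act in all steps up to $t=U^nT_*$. The bits $y^n_{T_*}(z)$ for $z\in Z$ are obtained from the registers at time $t$ by iterated votes. Their joint distribution is within total variation distance $tL^\beta\exp(-2^n)$ of the distribution of the occupation of the sites $z\in Z$ after the ideal process.
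\end{corollary}

\begin{proof}
Continue the evolution without noise, which does not affect these bits. By (R3) at level $n$, $y^n$ is constant after time $T_*$. By part 1 of the proof of Theorem \ref{th:main}, it equals the occupation of the sites $z$ at time $t_*$. The projectors $G_z$ and their products belong to $\MM(Z)$.
\end{proof}

\begin{remark}
The ideal process braids the anyons of the model and tests whether groups of them fuse to the vacuum. For the Levin-Wen model of the Fibonacci category, these operations, applied to pairs of anyons drawn from the vacuum, are universal for quantum computation {\rm\cite{FLW,KKR}}. A circuit with $g$ gates needs a braiding program of polynomial size. For an additional error $\epsilon$ due to noise, it suffices to take $2^n$ of order $\log(g/\epsilon)$. The overheads $Q^{2n}$ in space and $U^n$ in time are then polynomial in $\log(g/\epsilon)$.
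\end{remark}

\begin{remark}
The gates need no fine tuning. Mix each gate with weight $\epsilon$ of the completely depolarising channel on its support. The Choi matrix of the latter is positive definite. Hence every channel sufficiently close to the mixture is a convex combination of the original gate, with weight $1-2\epsilon$, and another channel. For small $\epsilon$ this is noise of rate at most $p_0$. The results therefore hold for all gates in a non-empty open set that does not depend on $L$, and in particular under small coherent perturbations of the mixed gates.
\end{remark}

Together, Theorem \ref{th:main} and its corollaries answer the three questions of the introduction. For a Kitaev model, $\MM(\emptyset)$ is the algebra of operators on the protected space, which \cite{Me} identifies with the quantum moduli algebra of the Drinfeld double. This algebra is thus preserved, for times exponential in a power of the system size, by a homogeneous local dynamics in which every component is noisy.

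\end{document}
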